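\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Large-$N$ Limit of the Angular Momentum Distribution\\ of the Laughlin Droplet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large-$N$ behavior of all angular-momentum occupation numbers of the $N$-electron Laughlin droplet at filling $1/M$. The results are proved for $M=3$, and for each larger odd $M$ on the condition that its parent Hamiltonian has a gap. Wen's chiral Luttinger liquid formula for the $k$th orbital from the edge is established for all $k\ll N^{1/2}$, together with its first two corrections. The first correction is found in closed form. The second is fixed by the surface tension of the associated plasma, which is shown to exist. We also obtain the absolute occupation of the outermost orbital, and prove that the whole distribution converges to a limiting profile which overshoots $1/M$ and approaches it exponentially in the interior. The derivation rests on an analytic interpolation between the weights for removing and for adding an electron.
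\end{abstract}

\maketitle

The lowest Landau level of a planar electron contains one orbital for each angular momentum $m\ge0$. If lengths are measured in units of $\sqrt2$ magnetic lengths, this orbital is $\phi_m(z)=(\pi m!)^{-1/2}z^m e^{-|z|^2/2}$, and it lies on a ring of radius $\sqrt m$. For odd $M\ge3$, Laughlin's droplet~\cite{laughlin} is
\begin{equation}
\Psi_N=\prod_{i<j}^N(z_i-z_j)^M\exp\Big(-\sum_i|z_i|^2/2\Big).
\end{equation}
Its outermost orbital has angular momentum $m_o=M(N-1)$ and radius $R=\sqrt{m_o}$. The occupation numbers $\langle n_m\rangle$ form the angular-momentum distribution function (AMDF). Near $m_o$ the AMDF plays the role of the momentum distribution of a one-dimensional system near its Fermi point.

Mitra and MacDonald~\cite{mm} proved that $\langle n_{m_o-1}\rangle=M\langle n_{m_o}\rangle$. Following a plasma argument of Wen~\cite{wen}, they proposed that for $k\ll N^{1/2}$
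\begin{equation}
\frac{\langle n_{m_o-k}\rangle}{\langle n_{m_o}\rangle}\simeq B(k)\equiv\binom{k+M-1}{M-1}=\prod_{j=1}^{M-1}\frac{k+j}{j},
\label{eq:wen}
\end{equation}
and tested this by Monte Carlo. They also found large oscillations farther from the edge. The power law has since been seen numerically on cylinders~\cite{numerics}. Finite-size expansions of edge-state norms have been developed from a screening hypothesis~\cite{drr,fbs}, and Can, Forrester, T\'ellez and Wiegmann~\cite{cftw} have predicted how the density outside the droplet is related to the plasma free energy. On the rigorous side, smooth linear statistics of the plasma are known to be Gaussian~\cite{clt}, which is the input to Wen's argument at fixed $k$. The exterior density has an upper bound which lacks the Luttinger power~\cite{thoma}, and thin cylinders are well understood~\cite{thin}. We know of no proof of Eq.~(\ref{eq:wen}) over its proposed range, of any correction to it, or of the existence of a limiting edge profile.

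In this paper we supply these proofs. We take one result from elsewhere. Let $H=\sum_{i<j}\Pi_{ij}$ be the parent Hamiltonian~\cite{haldane} on the infinite plane, where $\Pi$ projects a pair onto relative angular momenta below $M$. We need a $\gamma>0$ such that
\begin{equation}
H^2\ge\gamma H\quad\text{for every particle number.}
\label{eq:gap}
\end{equation}
For $M=3$ this is a recent theorem~\cite{gap}. For $M\ge5$ it is a hypothesis. Below, $C$, $\delta>0$ and the constants implied by $O(\cdot)$ depend only on $M$ and $\gamma$, and may change from line to line.

Our main result is that, uniformly for $0\le k\le m_o$,
\begin{equation}
\frac{\langle n_{m_o-k}\rangle}{\langle n_{m_o}\rangle}
=B(k)\left[1-\frac{M-1}{M+1}\,\frac{k(k-1)}{2R^2}
+\kappa\,\frac{k(k-1)(k+1+\frac32M)}{R^3}+O\Big(\frac{k^4}{R^4}\Big)\right],
\label{eq:ratio}
\end{equation}
with
\begin{equation}
\langle n_{m_o}\rangle=\frac{A}{R^{M-1}}\left[1+\frac{s}{2\sqrt N}+O\Big(\frac1N\Big)\right].
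\label{eq:amp}
\end{equation}
Thus Eq.~(\ref{eq:wen}) becomes exact whenever $k/R\to0$, and it fails at small fixed $k/R$. The constants are thermodynamic. Let $Q_N=\int|\Psi_N|^2\prod_i d^2z_i$, and let
\begin{equation}
Z_N=\frac{Q_N}{N!}\,e^{-E_N},\qquad E_N=\tfrac12MN^2\ln(MN)-\tfrac34MN^2,
\end{equation}
be the partition function of the plasma at coupling $\Gamma=2M$. We show that
\begin{equation}
-\ln Z_N=fN+s\sqrt N+O(\ln N),\qquad
A=\sqrt{2\pi^3}\,e^{f},\qquad
\kappa=-\frac{s\sqrt M}{2(M+1)(M+2)}.
\label{eq:free}
\end{equation}
The existence of $f$ is known~\cite{ls}, while the surface term had been conjectured~\cite{jmp,cftw}. Finally, there is a continuous function $F$, independent of $N$, such that for all $0\le m\le m_o$
\begin{equation}
\langle n_m\rangle=F(y)+O(e^{-\delta y}/R),\qquad F(y)=\frac1M+O(e^{-\delta y}),
\label{eq:profile}
\end{equation}
where $y=R-\sqrt m$ is the depth of the orbital. In the proofs we may assume that $N$ is large, since finitely many values of $N$ can be absorbed in the constants.

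We begin with some relations which hold for any $N$. Let $|N\rangle$ be the normalized droplet, $c_m$ the annihilation operator of $\phi_m$, and $P$ the projector onto the zero modes of $H$ in Fock space. The zero modes of definite particle number and angular momentum are the products of $\Psi_N$ with homogeneous symmetric polynomials. Removing an electron from a zero mode leaves a zero mode, so $c_mP=Pc_mP$. The center-of-mass operator $b^\dagger=\sum_iz_i=\sum_m\sqrt{m+1}\,c^\dagger_{m+1}c_m$ and its adjoint commute with $P$, and
\begin{equation}
b|N\rangle=0,\qquad \|b^\dagger|N\rangle\|^2=N.
\end{equation}
We shall use the following selection rules repeatedly. No $N$-electron zero mode has angular momentum below $MN(N-1)/2$. The only one at this value is $|N\rangle$, and the only one at the next value is $b^\dagger|N\rangle$.

Consider the sum of the weights for removing an electron and for adding one at zero energy,
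\begin{equation}
a_m=\|c_m|N\rangle\|^2+\|Pc_m^\dagger|N\rangle\|^2 .
\end{equation}
By the selection rules the first term vanishes for $m>m_o$ and the second for $m<m_o+M$. Hence $a_m=\langle n_m\rangle$ for $m\le m_o$, and $a_m=0$ at the next $M-1$ integers.

Two values on each side of this interval can be related exactly. As in Ref.~\cite{mm}, we expand
\begin{equation}
\Psi_N=\Big[z_1^{m_o}-Mz_1^{m_o-1}\sum_{j>1}z_j+\cdots\Big]e^{-|z_1|^2/2}\,\Psi_{N-1}(z_2,\dots,z_N)
\end{equation}
and read off
\begin{equation}
a_{m_o}=\pi N\,m_o!\,\frac{Q_{N-1}}{Q_N},\qquad
c_{m_o-1}|N\rangle=-\frac MR\,b^\dagger c_{m_o}|N\rangle,\qquad
a_{m_o-1}=Ma_{m_o}.
\label{eq:hole}
\end{equation}
On the other side, $m_o+M=MN$ and $a_{MN}=|\langle N|c_{MN}|N+1\rangle|^2$. This is the occupation of the outermost orbital of the droplet with $N+1$ electrons. The state $Pc^\dagger_{MN+1}|N\rangle$ is a multiple of $b^\dagger|N+1\rangle$, and $c_{MN+1}b^\dagger|N+1\rangle=\sqrt{MN+1}\,c_{MN}|N+1\rangle$. Therefore
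\begin{equation}
a_{MN+1}=\frac{MN+1}{N+1}\,a_{MN}.
\label{eq:particle}
\end{equation}

The gap links the two sides, because it makes the projected electron operator local. Let
\begin{equation}
\psi_z=e^{-|z|^2/2}\sum_m\frac{z^m}{\sqrt{m!}}\,c_m,\qquad \chi_z=\psi_zP=P\psi_zP .
\end{equation}
The operator $\psi_z$ annihilates a normalized coherent state, so $\|\psi_z\|=1$ and $\|\{\psi_z,\psi_w^\dagger\}\|=e^{-|z-w|^2/2}$. Clearly $\{\chi_z,\chi_w\}=0$. We claim that
\begin{equation}
\|\{\chi_z,\chi_w^\dagger\}\|\le Ce^{-\delta|z-w|}.
\label{eq:local}
\end{equation}
The proof adapts the standard passage from a Lieb--Robinson bound~\cite{lr} to clustering~\cite{hk}. The operator $H$ is bounded at each particle number, and
\begin{equation}
[\psi_z,H]=\int\langle z,z_1|\Pi|z_2,z_3\rangle\,\psi^\dagger_{z_1}\psi_{z_3}\psi_{z_2}\prod_{i=1}^3\frac{d^2z_i}{\pi}.
\end{equation}
The projector $\Pi$ is the identity on the center of mass and retains finitely many relative orbitals. Its coherent-state matrix element is therefore bounded by $C\exp(-\delta\sum_i|z_i-z|^2)$. Put $\psi_z(\tau)=e^{iH\tau}\psi_ze^{-iH\tau}$ and $\Lambda(z,\tau)=\|\{\psi_z(\tau),\psi_w\}\|+\|\{\psi_z(\tau),\psi_w^\dagger\}\|\le4$. Integrating the equation of motion and using the Leibniz rule gives, for $\tau\ge0$,
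\begin{equation}
\Lambda(z,\pm\tau)\le e^{-|z-w|^2/2}+C\int_0^{\tau}d\tau'\int d^2z'\,e^{-\delta|z-z'|^2}\Lambda(z',\pm\tau').
\end{equation}
Convolution with the Gaussian multiplies $e^{-|z-w|}$ by at most a constant. Iteration then yields $\Lambda\le Ce^{v|\tau|-|z-w|}$ for some $v>0$. Since $H\psi_zP=0$,
\begin{equation}
P\{\psi_z(\tau),\psi_w^\dagger\}P=\{\chi_z,\chi_w^\dagger\}+P\psi_z(1-P)e^{-iH\tau}\psi_w^\dagger P .
\end{equation}
Average this identity over $\tau$ with a centered Gaussian of variance $D=|z-w|$. By Eq.~(\ref{eq:gap}) the average of the last term has norm at most $e^{-\gamma^2D/2}$. Splitting the average of the left side at $|\tau|=D/2v$ bounds it by $Ce^{-D/2}+4e^{-D/8v^2}$. This proves Eq.~(\ref{eq:local}).

Locality along the edge implies analyticity in the angular momentum. We shall need this for several operators. Let $X=PXP$ be any bounded operator which removes one electron. Let $X_m$ be its component which lowers the angular momentum by $m$, and let $X(\theta)=\sum_me^{im\theta}X_m$ be its rotated copy. Suppose that
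\begin{equation}
\|\{X(\theta),X^\dagger\}\|\le\epsilon^2e^{-2\delta R|\theta|}\qquad(|\theta|\le\pi).
\label{eq:hyp}
\end{equation}
Then
\begin{equation}
S_X(k)=\int_{-\pi}^{\pi}\frac{d\theta}{2\pi}\,e^{-i(m_o-k)\theta}\,\langle N|\{X(\theta),X^\dagger\}|N\rangle
\label{eq:S}
\end{equation}
is an entire function of $k$, bounded by $C\epsilon^2/R$ for $|k|\le\delta R$. At integers it equals $\|X_{m_o-k}|N\rangle\|^2+\|X_{m_o-k}^\dagger|N\rangle\|^2$. By the selection rules it vanishes at $k=-1,\dots,-(M-1)$, and these are exactly the zeros of $B(k)$. So $S_X/B$ is entire. On the circle $|k|=\delta R$ we have $|B(k)|\ge R^{M-1}/C$, and the maximum principle gives
\begin{equation}
|S_X(k)/B(k)|\le C\epsilon^2R^{-M}\qquad(|k|\le\delta R).
\label{eq:divide}
\end{equation}

Take first $X=\chi_R$, the field at the point $z=R$. Equation~(\ref{eq:hyp}) holds with $\epsilon=O(1)$, and $S_X(k)=p(k)\,a_{m_o-k}$ at integers $k\le m_o$, where
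\begin{equation}
p(k)=\frac{e^{-m_o}m_o^{m_o-k}}{(m_o-k)!}=\frac{e^{-k^2/2R^2}}{\sqrt{2\pi}\,R}\,[1+O(1/R)].
\label{eq:p}
\end{equation}
The second form is Stirling's formula, valid for complex $|k|\le R$. It follows that $\varphi_N=R^{M-1}S_X/(pB)$ is analytic in $|k|\le\delta R$ and bounded there {\it uniformly in $N$}, and that
\begin{equation}
a_{m_o-k}=R^{1-M}B(k)\,\varphi_N(k).
\label{eq:factor}
\end{equation}
Wen's binomial coefficient thus records the $M-1$ orbitals in which an electron can be neither removed nor added at zero energy. The remaining factor varies only on the scale $k\sim R$.

The exact relations now determine this factor near $k=0$. Write $A_N=R^{M-1}\langle n_{m_o}\rangle$. For odd $M$ we have $B(-M)=1$ and $B(1)=B(-M-1)=M$. Equations~(\ref{eq:hole}) and~(\ref{eq:particle}), with the meaning of $a_{MN}$, become
\begin{align}
\varphi_N(0)&=\varphi_N(1)=A_N,\label{eq:c1}\\
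\varphi_N(-M-1)&=\Big[1-\frac{M-1}{R^2+2M}\Big]\varphi_N(-M),\label{eq:c2}\\
A_{N+1}&=(1+M/R^2)^{(M-1)/2}\,\varphi_N(-M).\label{eq:c3}
\end{align}
Newton interpolation at $k=0,1,2,3$, with the contour integral for the remainder, gives for integers $|k|\le\delta R/2$
\begin{equation}
\varphi_N(k)=A_N+\beta_2\,k(k-1)+\beta_3\,k(k-1)(k-2)+O(k^4/R^4),
\label{eq:newton}
\end{equation}
where
\begin{equation}
\beta_j=\oint_{|k|=\delta R}\frac{dk}{2\pi i}\,\frac{\varphi_N(k)}{k(k-1)\cdots(k-j)}=O(R^{-j}).
\label{eq:beta}
\end{equation}
The linear term is absent by Eq.~(\ref{eq:c1}). Inserting Eq.~(\ref{eq:newton}) in Eq.~(\ref{eq:c2}) we find
\begin{equation}
\beta_2=-\frac{M-1}{M+1}\,\frac{A_N}{2R^2}+\frac32(M+2)\beta_3+O(R^{-4}).
\label{eq:b2}
\end{equation}
When this is used in Eq.~(\ref{eq:c3}) the terms of order $R^{-2}$ cancel, leaving
\begin{equation}
A_{N+1}-A_N=\tfrac12M(M+1)(M+2)\,\beta_3+O(R^{-4}).
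\label{eq:step}
\end{equation}
The right side is $O(N^{-3/2})$, which is summable. Hence $A_N=A+O(1/R)$ for some $A\ge0$.

We must exclude $A=0$. By Eq.~(\ref{eq:hole}), the product of the outermost occupations of the first $N$ droplets is $\pi^NN!\,Q_N^{-1}\prod_{j<N}(Mj)!$. The Stirling and Euler--Maclaurin formulas give
\begin{equation}
\sum_{j<N}\ln(Mj)!=E_N-\tfrac12(M-1)N[\ln(MN)-1]+\tfrac12N\ln2\pi+O(\ln N),
\end{equation}
and so
\begin{equation}
\sum_{j=2}^N\ln A_j=-\ln Z_N+\tfrac12N\ln(2\pi^3)+O(\ln N).
\label{eq:sum}
\end{equation}
It therefore suffices to know that $Z_N\le C^N$. This is the classical stability of the plasma~\cite{onsager}, whose proof we recall. Spread each particle over a unit circle centered on it, and let $\rho$ be the resulting probability measure. Let $\sigma$ be the uniform probability measure on $|z|^2\le MN$, and put $I(\rho,\sigma)=\iint\ln|z-z'|\,d\rho(z)\,d\sigma(z')$. The logarithm is subharmonic and a unit circle has no self-energy, so $\sum_{i\ne j}\ln|z_i-z_j|\le N^2I(\rho,\rho)$. The neutral charge $\rho-\sigma$ has nonnegative energy, so
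\begin{equation}
I(\rho,\rho)\le2I(\rho,\sigma)-I(\sigma,\sigma)\le\tfrac12\ln(MN)-\tfrac34+\frac{1}{MN}\int|z|^2d\rho .
\end{equation}
Together these give $|\Psi_N|^2\le e^{E_N+N}$ everywhere. The mean of $\sum_i|z_i|^2$ is $N+MN(N-1)/2\le MN^2/2$. At least half of $Q_N$ therefore comes from the ball $\sum_i|z_i|^2\le MN^2$, whose volume is $(\pi MN^2)^N/N!$. Thus $Z_N\le2(\pi Me^3)^N$, and $A>0$.

Dividing Eq.~(\ref{eq:newton}) by $A_N$ and using Eq.~(\ref{eq:b2}) now gives Eq.~(\ref{eq:ratio}), with the bounded number $\kappa_N=R^3\beta_3/A_N$ in place of $\kappa$. (For $k>\delta R/2$ that equation follows from $\langle n_m\rangle\le1$.) This proves Wen's formula and its first correction. To show that $\kappa_N$ converges, and to reach the interior, we compare successive droplets.

For real $r$ and $t$ put $\zeta=r+it$, and define
\begin{equation}
K=e^{-2irt}\{\chi_\zeta,\chi^\dagger_{\bar\zeta}\},\qquad
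u_N(r,t)=\langle N|K|N\rangle=e^{-2t^2}e^{-\zeta^2}\sum_ma_m\frac{\zeta^{2m}}{m!}.
\label{eq:u}
\end{equation}
A prime will denote $\partial/\partial r$. From $[b,c_m]=-\sqrt{m+1}\,c_{m+1}$, $[b,c_m^\dagger]=\sqrt m\,c^\dagger_{m-1}$ and their adjoints,
\begin{equation}
\langle N|[b,K]|N\rangle=\langle N|[K,b^\dagger]|N\rangle=-\tfrac12u_N'.
\end{equation}
Define $K_n$ and $K(\alpha)$ as for $X$. The selection rules give $K_1|N\rangle=0$, $K_0|N\rangle=u_N|N\rangle$ and $K_{-1}|N\rangle=-(u_N'/2N)\,b^\dagger|N\rangle$, with corresponding relations for the bra $\langle N-1|$. Let $\lambda=\langle N-1|\chi_R|N\rangle$. Using Eq.~(\ref{eq:hole}), $p(1)=p(0)$ and $[\chi_R,b^\dagger]=R\chi_R$, we obtain three exact identities:
\begin{equation}
\frac1\lambda\langle N-1|[K_n,\chi_R]|N\rangle=
\begin{cases}
(M/2R)\,u'_{N-1},& n=1,\\
u_{N-1}-u_N,& n=0,\\
(R/2N)\,u_N',& n=-1.
\end{cases}
\label{eq:three}
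\end{equation}

Locality forces these three quantities to be nearly equal. To see this, note that any nested graded commutator of six fields $\chi$ or $\chi^\dagger$ has norm at most $Ce^{-\delta D}$, where $D$ is now the diameter of the set of six positions. Indeed, the positions split into two groups at least $D/5$ apart. Expand the commutator and move the fields of one group to the left of the others. By Eq.~(\ref{eq:local}) each exchange costs an exponentially small error. What remains is the value for two exactly anticommuting groups, which is zero.

We apply this to
\begin{equation}
X=\int_{-\pi}^{\pi}\frac{d\alpha}{2\pi}\,g(\alpha)\,[K(\alpha),\chi_R].
\end{equation}
The positions which occur in $\{X(\theta),X^\dagger\}$ are $Re^{i\theta}$, $e^{i(\theta+\alpha)}(r\pm it)$, $R$ and $e^{i\alpha'}(r\pm it)$. Their diameter is at least as large as each of $2|t|$, $|re^{i\alpha}-R|$, $|re^{i\alpha'}-R|$ and $R|e^{i\theta}-1|$. For $r\ge-2$ it is thus at least a constant times $|t|+|r-R|+R(|\alpha|+|\alpha'|+|\theta|)$. So Eq.~(\ref{eq:hyp}) holds with
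\begin{equation}
\epsilon=C\omega\int_{-\pi}^{\pi}|g(\alpha)|\,e^{-\delta R|\alpha|}d\alpha,\qquad \omega=e^{-\delta|t|-\delta|r-R|}.
\end{equation}
By Eq.~(\ref{eq:divide}), $|\langle N-1|X|N\rangle|^2\le S_X(0)\le C\epsilon^2R^{-M}$. Since $A>0$, we also have $|\lambda|^2=p(0)A_NR^{1-M}\ge R^{-M}/C$. Hence $|\langle N-1|X|N\rangle/\lambda|\le C\epsilon$. Choosing in turn $g=e^{i\alpha}$, $g=1$ and $g=1-\cos\alpha$, and using Eq.~(\ref{eq:three}), we find
\begin{gather}
u_N'=O(\omega),\qquad u_{N-1}-u_N=O(\omega/R),\label{eq:first}\\
u_{N-1}-u_N-\frac M{4R}\,u'_{N-1}-\frac R{4N}\,u_N'=O(\omega/R^3).\label{eq:transport}
\end{gather}
Each quantity in Eq.~(\ref{eq:first}) is $e^{-2t^2}$ times an entire function of $\zeta$. Cauchy's estimate on disks of radius $1/(1+|t|)$ shows that its first two $r$ derivatives obey the same bound for $r\ge-1$, with a smaller $\delta$.

Equation~(\ref{eq:transport}) says that adding an electron displaces the edge almost rigidly. The radii of the two droplets differ by $h=R-\sqrt{R^2-M}$, and both $M/4R$ and $R/4N$ equal $h/2+O(R^{-3})$. Taylor's formula gives
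\begin{equation}
u_{N-1}(r-\tfrac h2,t)-u_N(r+\tfrac h2,t)=\frac{h^2}8\,(u_{N-1}''-u_N'')+O(\omega/R^3)=O(\omega/R^3).
\end{equation}
These errors are summable in $N$. There is consequently a function $U$, independent of $N$, such that
\begin{equation}
u_N(R-y,t)=U(y,t)+O\big(e^{-\delta|t|-\delta|y|}/R\big)\qquad(y\le R).
\label{eq:U}
\end{equation}
As a locally uniform limit, $e^{2t^2}U$ is entire in $y-it$. By Eq.~(\ref{eq:first}), $|\partial_yU|\le Ce^{-\delta|t|-\delta|y|}$. So $e^{2t^2}U$ has a limit $\nu$ as $y\to\infty$, and by the Cauchy--Riemann equations $\nu$ does not depend on $t$. Thus
\begin{equation}
U(y,t)-\nu e^{-2t^2}=O\big(e^{-\delta|t|-\delta y}\big)\qquad(y\ge0).
\label{eq:nu}
\end{equation}

We recover the AMDF by inverting Eq.~(\ref{eq:u}) on the arc $r+it=\sqrt m\,e^{i\theta/2}$:
\begin{equation}
a_m-\nu=\frac{m!\,e^m}{m^m}\int_{-\pi}^{\pi}\frac{d\theta}{2\pi}\,e^{im(\sin\theta-\theta)}\big[u_N(r,t)-\nu e^{-2t^2}\big].
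\label{eq:invert}
\end{equation}
For $m\le m_o/4$ the right side is $O(e^{-\delta R})$, by Eqs.~(\ref{eq:U}) and~(\ref{eq:nu}). For $m_o/4<m\le m_o$ the same bound holds for the range $|\theta|>\pi/2$. On the rest of the arc we use $t$ as the integration variable. There $r=\sqrt m-O(t^2/R)$, the phase factor is $1+O(|t|^3/R)$, and $d\theta=2m^{-1/2}[1+O(t^2/R^2)]\,dt$. The prefactor is $\sqrt{2\pi m}\,[1+O(R^{-2})]$. Equations~(\ref{eq:first}), (\ref{eq:U}) and~(\ref{eq:nu}) then give Eq.~(\ref{eq:profile}) with
\begin{equation}
F(y)=\sqrt{2/\pi}\int_{-\infty}^\infty U(y,t)\,dt
\end{equation}
and with $\nu$ in place of $1/M$. Summing over $m$ gives $N=\nu m_o+O(R)$, so $\nu=1/M$.

The same change of variable applies to Eq.~(\ref{eq:S}) with $X=\chi_R$. The expectation value there equals $e^{im_o\sin\theta}u_N(r,t)$ at $r+it=Re^{i\theta/2}$. For complex $|x|\le\delta$, with $\delta$ small enough, we obtain
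\begin{equation}
\pi R\,S_X(xR)=\int_{-\infty}^\infty e^{2ixt}\,U(0,t)\,dt+O(1/R).
\end{equation}
On the circle $|x|=\delta$ we have $B(xR)=(xR)^{M-1}[1+O(1/R)]/(M-1)!$. With Eq.~(\ref{eq:p}), this shows that $\varphi_N(xR)$ converges on that circle with error $O(1/R)$. Equation~(\ref{eq:beta}) then gives $\kappa_N=\kappa+O(1/R)$, which completes the proof of Eq.~(\ref{eq:ratio}). Now define $f$ and $s$ by the last two relations in Eq.~(\ref{eq:free}). Equation~(\ref{eq:step}) becomes
\begin{equation}
\ln A_{N+1}-\ln A_N=-\tfrac14s\,N^{-3/2}+O(N^{-2}).
\end{equation}
Summing from $N$ to infinity gives Eq.~(\ref{eq:amp}). Inserting the result in Eq.~(\ref{eq:sum}) gives the expansion of $\ln Z_N$ in Eq.~(\ref{eq:free}). All the stated results are now proved.

Table~\ref{tab:1} compares the expansions with values reported by Mitra and MacDonald. For $M=7$ and $N=15$ their Monte Carlo ratio $423\pm15$ lay well below Wen's value $462$. The first correction in Eq.~(\ref{eq:ratio}), which has no adjustable parameter, changes the prediction to $427$. For $M=3$ the free-energy fit of Ref.~\cite{cftw} corresponds to $f\approx-2.395$ and $s\approx0.825$, and hence to $A\approx0.718$ and $\kappa\approx-0.036$. With these values the expansion is already accurate for three electrons at $k=2$.

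The excess occupation which they saw near the edge survives as $N\to\infty$. The sum $\sum_{m\le m_o}(\langle n_m\rangle-1/M)$ equals $1-1/M$, while Eq.~(\ref{eq:profile}) makes it $2R\int_0^\infty[F(y)-1/M]\,dy+o(R)$. The integral must therefore vanish. Since $F(0)=0$ by Eq.~(\ref{eq:amp}), $F$ exceeds $1/M$ somewhere. This is the orbital counterpart of the density overshoot studied in Ref.~\cite{overshoot}. By Eq.~(\ref{eq:profile}), any oscillations die out within a depth independent of $N$. Such a layer holds a fraction of order $N^{-1/2}$ of the orbitals, which is consistent with the slow approach to $1/M$ found in Ref.~\cite{mm}.

We end with the limits of the argument. The gap entered only through Eq.~(\ref{eq:local}), so any proof of that inequality for $M\ge5$ would make the results unconditional there. We do not expect it to hold for very large $M$, where the plasma is believed to crystallize. The method establishes the existence of $f$, $s$ and $F$, but does not give them in closed form.

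\begin{table}[h]
\caption{Equations~(\ref{eq:ratio}) and~(\ref{eq:amp}), truncated after one, two and three terms, against the values of Ref.~\cite{mm}. The first of those values is exact and the other two are Monte Carlo estimates. The $M=7$ row assumes Eq.~(\ref{eq:gap}).}
\label{tab:1}
\begin{ruledtabular}
\begin{tabular}{cccccc}
$M,N$ & Quantity & One term & Two terms & Three terms & Ref.~\cite{mm}\\
\hline
3,3 & $\langle n_4\rangle/\langle n_6\rangle$ & 6 & 5.50 & 5.28 & 5.25\\
7,15 & $\langle n_{93}\rangle/\langle n_{98}\rangle$ & 462 & 427 & -- & $423\pm15$\\
3,25 & $10^2\langle n_{72}\rangle$ & 1.00 & 1.08 & -- & 1.07\\
\end{tabular}
\end{ruledtabular}
\end{table}

\end{document}
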